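\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\gh}{\mathfrak g}
\newcommand{\n}{\mathbf n}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lra}{\leftrightarrow}

\begin{document}

\title{Gibbs states of planar long-range Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82B20, 82B26, 60K35.}
\keywords{Long-range Ising model, Aizenman--Higuchi theorem, translation invariance, random currents.}

\begin{abstract}
Given $\alpha>3$, we consider the Ising model on $\Z^2$ with formal Hamiltonian
$$-\sum_{\{x,y\}}\frac{\sigma_x\sigma_y}{|x-y|^{\alpha}}.$$
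We prove that, at every non-critical temperature, each Gibbs state is a convex combination of the plus and minus states. In particular, no boundary condition can pin an interface.

Along the way we obtain a susceptibility bound that is uniform in the shape of the domain, a linear bound on the size of the interfaces, and a coupling of any Gibbs state with its own translate.

The range $\alpha>3$ is the one in which a straight interface has finite energy per unit length.
\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the classification of the Gibbs states of two-dimensional ferromagnets with interactions of infinite range.

We write $|x|$ for the maximum norm and $B_r(x):=\{y\in\Z^2:|y-x|\le r\}$, with $B_r:=B_r(0)$. We fix an even function $J:\Z^2\to[0,\infty)$ with $J(0)=0$. We assume that, for some $\gamma\ge\alpha>3$ and $A\ge1$,
\begin{equation}\label{J}
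A^{-1}|x|^{-\gamma}\le J(x)\le A|x|^{-\alpha}
\quad\text{and}\quad |J(x)-J(y)|\le A|x|^{-\alpha-1}
\end{equation}
whenever $x\ne0$ and $|x-y|=1$. The model case is $J(x)=\|x\|^{-\alpha}$, for any norm.

Given $\beta>0$, a finite set $\Lambda\subset\Z^2$ and $\zeta\in\{\pm1\}^{\Z^2}$, let $\mu^\zeta_\Lambda$ be the probability measure on the configurations equal to $\zeta$ outside $\Lambda$ with weights
$$\exp\Big(\beta\sum_{\{x,y\}\cap\Lambda\neq\varnothing}J(x-y)\,\sigma_x\sigma_y\Big).$$
A \emph{Gibbs state} is a probability measure on $\{\pm1\}^{\Z^2}$ having these conditional distributions. The constant boundary conditions produce two Gibbs states $\mu^+$ and $\mu^-$. We set
$$m(\beta):=\mu^+(\sigma_0)\quad\text{and}\quad\beta_c:=\inf\{\beta:m(\beta)>0\}.$$

For the nearest-neighbor model, Aizenman \cite{A} and Higuchi \cite{Hi} proved that all the Gibbs states are mixtures of $\mu^+$ and $\mu^-$. See \cite{GH} for another proof and \cite{CDIV} for the Potts model. These arguments use planarity: a circuit of equal spins screens its interior from the outside. For non-planar models of finite range, translation invariance at low temperature goes back to Dobrushin and Shlosman \cite{DS}.

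For power-law couplings nothing screens, and every spin feels the opposite phase, however far away it is. Coquille, van Enter, Le Ny and Ruszel \cite{CELR} showed that Dobrushin boundary conditions do not produce non-invariant states in this setting. Raoufi \cite{R} proved that the \emph{translation invariant} Gibbs states are mixtures of $\mu^+$ and $\mu^-$. To our knowledge, the classification of all the Gibbs states has remained open. Our main result gives it for $\alpha>3$:

\begin{theorem}[Classification of the Gibbs states]\label{MAIN}
Assume \eqref{J} and let $\beta\ne\beta_c$. Then every Gibbs state has the form $t\mu^++(1-t)\mu^-$ with $t\in[0,1]$. The same holds at $\beta=\beta_c$ if $m(\beta_c)=0$.
\end{theorem}

The proof compares a state with its translate by one lattice step. If the two can be glued along a large circle at bounded cost, they cannot be mutually singular. This principle goes back to \cite{BLP}, and a similar comparison with translates is used for planar nonlocal minimal cones in \cite{SV}.

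The obstacle here is thermal noise. A configuration differs from its own translate at a positive fraction of the sites of any circle. We therefore translate the interfaces only, and keep the noise in place. Let $\tau_e\mu$ be the law of $(\sigma_{x-e})_x$ under $\mu$. The outcome is the following:

\begin{theorem}[Coupling with the translate]\label{COUP}
Let $\beta>\beta_c$. There exists $C>0$ such that, for any Gibbs state $\mu$, any coordinate vector $e$ and any integer $R\ge1$, there is a coupling of $\sigma\sim\mu$ and $\sigma'\sim\tau_e\mu$ with
$$\sigma'_x=\sigma_{x-e}\ \text{ for all }x\notin B_R\qquad\text{and}\qquad
\EE\,\#\{x\in B_R:\sigma_x\ne\sigma'_x\}\le CR.$$
\end{theorem}

In the plane, this leaves a bounded number of disagreements on a typical circle.

\begin{rem}
For $J(x)=\|x\|_1^{-\alpha}$ with $\alpha<4$, one has $m(\beta_c)=0$ by \cite{ADS}. Hence, for these couplings and $3<\alpha<4$, Theorem \ref{MAIN} covers every temperature. We do not treat the range $2<\alpha\le3$, nor a critical point at which the magnetization is positive.
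\end{rem}

\section{Additional results}\label{ADD}

We now state the properties of the pure phases on which Theorem \ref{COUP} rests. The regions between the interfaces have an arbitrary shape and many small holes, so we need estimates that do not depend on the domain.

Given a finite $W\subset\Z^2$, we set
$$\partial W:=\{x\in W:\dist(x,W^c)=1\}\quad\text{and}\quad J(x,W^c):=\sum_{y\notin W}J(x-y).$$
For $h_0>0$, we denote by $\langle\cdot\rangle_W$ the Ising measure on $W$ with weights
\begin{equation}\label{hW}
\exp\Big(\beta\sum_{\{x,y\}\subset W}J(x-y)\sigma_x\sigma_y+\beta\sum_{x\in W}h_x\sigma_x\Big),
\qquad h_x:=\frac{h_0}{\dist(x,W^c)^{\gamma}}.
\end{equation}

\begin{theorem}[Uniform susceptibility bound]\label{SUSC}
Let $\beta>\beta_c$ and $h_0>0$. There exists $C>0$ such that, for any finite $W$ and any $y\in W$,
$$\sum_{x\in W}\big(\langle\sigma_x\sigma_y\rangle_W-\langle\sigma_x\rangle_W\langle\sigma_y\rangle_W\big)\le C.$$
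\end{theorem}

For the nearest-neighbor model in dimension at least three, exponential decay of the truncated correlations was proved in \cite{DGR}. We also use random currents, with a different argument. As a consequence, a weak boundary field is almost as effective as the plus boundary condition:

\begin{corollary}[Influence of the boundary]\label{INF}
In the setting of Theorem \ref{SUSC},
$$\sum_{x\in W}\big(\mu^+_W(\sigma_x)-\langle\sigma_x\rangle_W\big)\le C\,|\partial W|.$$
\end{corollary}

The last result concerns the random-cluster (FK) representation, for which we refer to \cite{Gr}. Every pair $e=\{x,y\}$ is an edge, of length $|x-y|$, with parameter $p_e=1-e^{-2\beta J_e}$, where $J_e:=J(x-y)$. The cluster weight is $2$. Two sites of $N\Z^2$ are called adjacent if their distance is $N$.

\begin{prop}[Coarse graining]\label{CG}
Let $\beta>\beta_c$. There exist integers $L\ge N\ge1$ with the following property. Let $T\subset\Z^2$ be finite, and let $\omega$ be an FK configuration, with arbitrary wiring, on the edges in $T$ of length at most $L$.

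Then $\omega$ can be coupled with an independent-site percolation on $N\Z^2$, with sites closed with probability $10^{-4}$, in such a way that:
\begin{itemize}
\item[i)] each open site $s$ with $B_L(s)\subset T$ is assigned a vertex $a(s)\in B_N(s)$;
\item[ii)] if two such sites $s,s'$ are adjacent, then $a(s)$ and $a(s')$ are joined in $\omega$.
\end{itemize}
\end{prop}

Its proof follows the scheme of Severo \cite{S}, which builds on \cite{B,BT,LP}. The long edges and the dimension require changes, so we give it in full in Appendix \ref{APP}.

The paper is organized as follows. Section \ref{PRE} recalls some standard tools and introduces the good blocks. Theorem \ref{SUSC} and Corollary \ref{INF} are proved in Section \ref{CUR}. In Section \ref{EXP} we explore the interfaces of an arbitrary state. Theorems \ref{COUP} and \ref{MAIN} are then proved in Sections \ref{SCOUP} and \ref{SMAIN}.

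\section{Preliminaries}\label{PRE}

Until Section \ref{SMAIN} we take $\beta>\beta_c$. Lowering $\alpha$ preserves \eqref{J}, so we suppose that $\alpha\le4$. The constants $C,c>0$ may depend on $J$ and $\beta$, and in Section \ref{CUR} also on $h_0$.

Since $\alpha>3$, we have $\sum_z|z|J(z)<\infty$. For each $z$, at most $|z|\,|\partial W|$ points $x\in W$ satisfy $x+z\notin W$. Hence
\begin{equation}\label{per}
\sum_{x\in W}J(x,W^c)\le C\,|\partial W|.
\end{equation}

We use freely the Griffiths, FKG and GHS inequalities, the Edwards--Sokal coupling and the comparison between FK boundary conditions. We write $\phi^0_\Lambda$ and $\phi^1_\Lambda$ for the free and wired FK measures. Given all the other edges, an edge $e$ is open with probability between $\tanh(\beta J_e)$ and $p_e$.

We rely on two results of Raoufi \cite{R}, valid for summable, irreducible, translation invariant ferromagnetic couplings on $\Z^d$ and for every $\beta$:
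\begin{itemize}
\item[(F1)] every translation invariant Gibbs state is a mixture of $\mu^+$ and $\mu^-$;
\item[(F2)] the measures $\phi^0_\Lambda$ and $\phi^1_\Lambda$ have the same limit $\phi$ as $\Lambda\nearrow\Z^2$.
\end{itemize}

Next we define good blocks in the spirit of \cite{P}. Let $v$ be a large integer, $r:=v^2$ and $K:=v^4$. An edge is \emph{short} if its length is at most $r$, and \emph{long} otherwise. The \emph{short cluster} of a vertex is its cluster for the open short edges. A vertex is \emph{large} if its short cluster has at least $v$ vertices, and \emph{small} otherwise.

We tile $\Z^2$ by square blocks of side $K$, with the maximum distance between blocks, so that each block has eight neighbors. Let $Q^{(j)}$ be the union of the blocks at distance at most $j$ from $Q$, and let $F_Q$ be the set of short edges contained in $Q^{(2)}$. Since $vr\le K$, the state of $F_Q$ determines which vertices of $Q^{(1)}$ are large.

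A block $Q$ is \emph{good} if it contains a large vertex and all the large vertices of $Q^{(1)}$ are joined by open edges of $F_Q$. Otherwise it is \emph{bad}. In the Edwards--Sokal coupling, the \emph{sign} of a good block is the common spin of its large vertices. Neighboring good blocks have the same sign.

\begin{lemma}\label{GOOD}
Let $M>0$ and let $v$ be large enough. If $Q^{(2)}\subset\Lambda$ then, under $\phi^1_\Lambda$ and given all the edges outside $F_Q$, the block $Q$ is bad with probability at most $K^{-M}$.
\end{lemma}

\begin{proof}
Let $w:=\log^2K$ and apply Proposition \ref{CG} with $T:=Q^{(2)}$. Except with probability $CK^2e^{-cw}$, all the closed clusters of sites that meet $T$ have diameter at most $w$.

In that case, any point within distance $3K/2$ of $Q$ is within distance $3w$ of an open site not surrounded by one of these clusters. Two such sites are joined by an open path: follow the segment between them and go around the closed clusters that it meets. Hence there is a cluster $\mathcal K$ of edges of length at most $L$ passing within distance $4w$ of all these points. In particular, $Q$ contains a large vertex.

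Condition on the edges of length at most $L$. To each vertex $y\notin\mathcal K$ within distance $5K/4$ of $Q$, assign an edge joining $y$ to $\mathcal K$ with length in $(L,15w]$. Explore the short cluster of a given $x\in Q^{(1)}$, testing first the assigned edge of each new vertex. Each test succeeds with conditional probability at least $cw^{-\gamma}$. So $x$ is large and not joined to $\mathcal K$ in $F_Q$ with probability at most $(1-cw^{-\gamma})^{v-1}$. A union bound over $x$ concludes the proof.
\end{proof}

\section{Random currents and proof of Theorem \ref{SUSC}}\label{CUR}

We represent the field in \eqref{hW} by edges of coupling $h_x$ between $x\in W$ and a ghost vertex $\gh$. No constant in this section depends on $W$.

A current $\n$ assigns a nonnegative integer to each edge and has weight $\prod_e(\beta J_e)^{\n_e}/\n_e!$. Its sources are the vertices of odd degree. Let $\PP$ be the law of two independent sourceless currents $\n_1,\n_2$ on $W\cup\{\gh\}$. An edge is open if $\n_1+\n_2$ is positive on it. We denote by $\mathcal C_z$ the cluster of $z$ and set $D:=W\setminus\mathcal C_\gh$.

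Let $g_D(x,y)$ be the two-point function of the Ising model on $D$ with free boundary condition and no field, extended by zero outside $D$. Given $D$, the two currents inside $D$ are independent and sourceless. The switching lemma (see \cite{GHS,AF,ADS}) then gives
\begin{gather}
\langle\sigma_x\sigma_y\rangle_W-\langle\sigma_x\rangle_W\langle\sigma_y\rangle_W=\EE\,g_D(x,y),\label{sw1}\\
\PP(x\lra y\mid D)=g_D(x,y)^2\qquad\text{for }x,y\in D.\label{sw2}
\end{gather}
It also shows that $\langle\prod_{x\in X}\sigma_x\rangle_W^2$ is the probability that every cluster other than $\mathcal C_\gh$ contains an even number of points of $X$. Hence, if $\sigma$ and $\tilde\sigma$ are independent samples of $\langle\cdot\rangle_W$, then
\begin{equation}\label{xor}
\begin{gathered}
(\sigma_x\tilde\sigma_x)_{x\in W}\text{ has the law obtained by giving the sign $+$ to }\mathcal C_\gh\\
\text{and independent uniform signs to the other clusters.}
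\end{gathered}
\end{equation}

We first show that the ghost cluster is dense in the FK model, and then use \eqref{xor} to transfer this property to the currents. In the FK model on $W\cup\{\gh\}$, call \emph{skeleton} the set of vertices joined to $\gh$ by open edges that are ghost edges or have length at most $L$.

\begin{lemma}\label{SKEL}
If $w$ is large and $B_w(y)\subset W$, then the skeleton meets $B_w(y)$ with probability at least $1-e^{-cw}$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{CG} with $T:=W$. Suppose that there are fewer than $w/(10N)$ disjoint open paths of sites from $B_{w/2}(y)$ to infinity. By Menger's theorem, there is then a circuit of sites around this box, of some length $j\ge w/N$, at least half of whose sites are closed. This has probability at most $\sum_{j\ge w/N}Cj\,16^j\,10^{-2j}\le e^{-cw}$.

Otherwise, stop each path just before its first site $s$ with $B_L(s)\not\subset W$. We obtain at least $cw$ distinct vertices, within distance $L+2N$ of $W^c$, that are joined to $B_w(y)$. The ghost edge of each of them is open with conditional probability at least $c$.
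\end{proof}

\begin{lemma}\label{VOID}
If $a$ is large and $B_{2a}(x)\subset W$, then $\PP(B_a(x)\subset D)\le e^{-a^c}$.
\end{lemma}

\begin{proof}
Let $B:=B_a(x)$. By \eqref{xor}, on the event $B\subset D$ the sum $\sum_B\sigma_y\tilde\sigma_y$ is symmetric. So it is enough to bound the probability that this sum is nonpositive.

Let $\omega,\tilde\omega$ be the FK configurations coupled with $\sigma,\tilde\sigma$, and let $G,\tilde G$ be the sets of points of $B$ that they join to $\gh$. Set $w:=a^{1/(100\gamma)}$. By Lemma \ref{SKEL}, except with probability $e^{-a^c}$, both skeletons meet every box of radius $w$ in $B_{2a}(x)$.

Condition on the ghost edges and on the edges of length at most $L$. In each copy, assign to each $y\in B$ outside the skeleton an edge to the skeleton with length in $[2w,4w]$. These edges are distinct, and each is open with conditional probability at least $q:=ca^{-1/100}$. Therefore, except with probability $e^{-a^c}$:
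\begin{itemize}
\item $|G\cap\tilde G|\ge q^2a^2$;
\item in both copies, every cluster not containing $\gh$ has at most $\sqrt a$ points in $B$.
\end{itemize}
For the second claim, explore the cluster of a point of $B$ and test the assigned edge whenever a new point of $B$ is reached.

Now write
$$\sum_{B}\sigma_y\tilde\sigma_y=|G\cap\tilde G|+\sum_{G\setminus\tilde G}\tilde\sigma_y+\sum_{B\setminus G}\sigma_y\tilde\sigma_y.$$
Given $\omega,\tilde\omega$ (and also $\tilde\sigma$, for the last term), each of the last two terms is a sum of independent uniform signs whose squared coefficients add up to at most $Ca^{5/2}$. Hoeffding's inequality concludes the proof.
\end{proof}

From now on, $\eta:=(\alpha-3)/10$. The next proof compares two explorations of the same cluster, an idea taken from \cite{AKN,Hu}.

\begin{lemma}\label{TAIL}
For any $z\in W$ and any large $\rho$,
$$\PP\big(z\in D,\ |\mathcal C_z\cap B_{2\rho}(z)|\ge\rho^\eta\big)\le e^{-\rho^c}.$$
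\end{lemma}

\begin{proof}
Let $a:=\rho^{\eta/(10\gamma)}$. Call \emph{test edges} the ghost edges and those of length at most $a$. By Lemma \ref{VOID}, except with probability $e^{-\rho^c}$,
\begin{equation}\label{contact}
\text{every }x\in W\cap B_{2\rho}(z)\text{ has a test edge to }\mathcal C_\gh\text{ with coupling at least }ca^{-\gamma}.
\end{equation}
Here we use the ghost edge itself when $\dist(x,W^c)\le2a$.

Condition on the parities of $\n_1$ and $\n_2$. The edges on which both are even are then open independently, with probabilities $q_e=1-\cosh^{-2}(\beta J_e)\ge cJ_e^2$. All the other edges are open.

Explore $\mathcal C_z$ according to a fixed rule, processing one vertex at a time and revealing all its unrevealed edges. Let $X$ be the sum of $q_e-1_{\{e\text{ open}\}}$ over the even test edges revealed while processing vertices of $B_{2\rho}(z)$. This is the final value of a martingale with increments bounded by $1$.

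Alternatively, explore $\mathcal C_\gh$ first. Then, if $z\in D$, run the same exploration of $\mathcal C_z$, and define $X'$ in the same way, omitting the edges that touch $\mathcal C_\gh$. This is also the final value of such a martingale.

Suppose that $z\in D$, that \eqref{contact} holds and that $|\mathcal C_z\cap B_{2\rho}(z)|=V$. The omitted edges are closed, hence even, so $X-X'\ge ca^{-2\gamma}V$. Both martingales have at most $Ca^2V$ steps. By the maximal form of Azuma's inequality, this has probability at most $4\exp(-cVa^{-4\gamma-2})$. Since $a^{4\gamma+2}\le\rho^{\eta/2}$, summing over $V\ge\rho^\eta$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SUSC}]
Let $\rho_0$ be a large constant. For $z\in D$, let $\rho_z$ be the least integer $\rho\ge\rho_0$ such that
$$\PP\big(|\mathcal C_z\cap B_{2\rho}(z)|\ge\rho^\eta\mid D\big)\le\rho^{-10},$$
and set $\rho_z:=0$ for $z\notin D$. By Lemma \ref{TAIL} and Markov's inequality, each moment of $\rho_z$ is bounded uniformly in $z$ and $W$.

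Fix $D$ and $z\in D$. Write $g:=g_D$, $\rho:=\rho_z$ and $k:=\rho^\eta$, and let the boxes be centered at $z$. By \eqref{sw2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{l1}
\sum_{u\in B_{2\rho}}g(z,u)^2\le2k\qquad\text{and}\qquad\sum_{u\in B_{2\rho}}g(z,u)\le C\rho\sqrt k.
\end{equation}
Moreover, for any edge $\{u,u'\}$,
$$\PP\big(z\lra u,\ \{u,u'\}\text{ open}\mid D\big)\le2\beta J(u-u')\,g(z,u)\,g(z,u').$$
Indeed, removing one unit of current from this edge costs a factor at most $\beta J(u-u')$ and creates the sources $u,u'$, which are still joined to $z$. The switching lemma then gives the product $g(z,u)g(z,u')$.

If $\mathcal C_z$ has fewer than $k$ points in $B_{2\rho}$ and leaves $B_{\rho/2}$, it contains an open edge of length at least $\rho/(2k)$ starting in $B_{\rho/2}$. Hence, by \eqref{sw2} and \eqref{l1},
\begin{equation}\label{ann}
\sum_{u\in B_{2\rho}\setminus B_{\rho/2}}g(z,u)^2\le C\rho^{-8}+Ck\,(\rho/k)^{2-\alpha}\rho\sqrt k\le C\rho^{-6\eta}.
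\end{equation}

For integers $s\in[\rho,2\rho]$, we consider
$$\Theta_s:=\beta\sum_{u\in B_s,\ u'\notin B_s}g(z,u)\,J(u-u')\,(1+|u'-z|)^\eta.$$
By \eqref{l1}, the points $u\in B_{\rho/2}$ contribute at most $C\rho^{3-\alpha+3\eta/2}$. A given pair $u,u'$ is counted for at most $|u-u'|$ values of $s$, and $\sum_x|x|^{1+\eta}J(x)<\infty$. So, by \eqref{ann}, the other points contribute on average over $s$ at most
$$C\rho^{\eta-1}\sum_{u\in B_{2\rho}\setminus B_{\rho/2}}g(z,u)\le C\rho^{-2\eta}.$$
If $\rho_0$ is large, we can therefore choose $s$ with $\Theta_s\le1/2$.

The Simon--Lieb inequality (see \cite{DT}) gives, for $x\notin B_s$,
$$g(z,x)\le\beta\sum_{u\in B_s,\ u'\notin B_s}g(z,u)\,J(u-u')\,g(u',x).$$
Let $\chi(z):=\sum_xg(z,x)$, $\psi(z):=(1+|z-y|)^\eta$ and $M:=\max_W\chi/\psi$. Since $\psi(u')\le\psi(z)(1+|u'-z|)^\eta$, we obtain
$$\chi(z)\le C\rho_z^2+\tfrac12M\psi(z).$$
Thus $\chi(y)\le M\le C\max_z\rho_z^2/\psi(z)$. Taking $p:=3/\eta$, we conclude that
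$$\EE\chi(y)\le C\Big(\sum_{z\in W}\frac{\EE\rho_z^{2p}}{(1+|z-y|)^3}\Big)^{1/p}\le C.$$
In view of \eqref{sw1}, this is the desired bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{INF}]
Add to \eqref{hW} the field $tJ(\cdot,W^c)$, with $t\in[0,1]$. By the GHS inequality the total magnetization is concave in $t$, and for $t=1$ it is at least that of $\mu^+_W$. By Theorem \ref{SUSC} and \eqref{per}, its derivative at $t=0$ is at most $C|\partial W|$.
\end{proof}

\section{Exploration of the interfaces}\label{EXP}

Here we show that, under any boundary condition, one can reveal a set of linear size outside which the system splits into independent pure phases.

\begin{prop}\label{INT}
There exist $K$, $h_0$ and $C$ such that the following holds. Let $R$ be large, let $\Lambda$ be the union of the blocks contained in $B_{R-1}$, and let $\sigma\sim\mu^\zeta_\Lambda$.

Then there is a random variable $\mathcal H$, coupled with $\sigma$, which determines disjoint sets $W_i\subset\Lambda$ and signs $\epsilon_i$ such that:
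\begin{itemize}
\item[i)] $\EE\big(|\Lambda\setminus\bigcup_iW_i|+\sum_i|\partial W_i|\big)\le CR$;
\item[ii)] given $\mathcal H$, the restrictions of $\sigma$ to the sets $W_i$ are independent;
\item[iii)] if $W\subset W_i$ and every point of $\partial W$ is within distance $2$ of $W_i^c$, then the law of $\epsilon_i\sigma|_W$ given $\mathcal H$ is stochastically dominated by $\mu^+_W$, and its mean at each $x\in W$ is at least $\langle\sigma_x\rangle_W$.
\end{itemize}
\end{prop}

The rest of this section is devoted to its proof. Let $(\sigma,\omega)$ be the Edwards--Sokal coupling for $\mu^\zeta_\Lambda$. The law of $\omega$ is $\phi^1_\Lambda$ conditioned on not joining exterior vertices with opposite values of $\zeta$. This condition holds if all the edges leaving $\Lambda$ are closed. Hence, by \eqref{per},
\begin{equation}\label{tilt}
\PP(\omega\in\cdot\,)\le e^{CR}\,\phi^1_\Lambda(\,\cdot\,).
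\end{equation}

\subsection*{The algorithm}
A block $Q$ is \emph{inner} if $Q^{(2)}\subset\Lambda$. The other blocks are \emph{outer} and are regarded as bad. To \emph{examine} an inner block means to reveal $F_Q$ and, if $Q$ is good, its sign.

At any time, $\mathcal D$ denotes the set of the outer blocks and of the examined bad blocks. The \emph{regions} are the components of the complement of $\mathcal D$, where blocks are connected when they share a side. A vertex of an inner block is \emph{marked} if its block is a neighbor of a block of $\mathcal D$, or if it is an endpoint of a revealed open long edge.

As long as possible, we apply the first applicable rule in the following list, breaking ties in a fixed way.
\begin{itemize}
\item[(R1)] Examine an unexamined inner block that is a neighbor of a block of $\mathcal D$.
\item[(R2)] Suppose that two examined good blocks $Q,Q'$ in the same region have opposite signs. Go alternately through the successive blocks to the right of $Q$ and of $Q'$, examining the unexamined inner ones and exhausting (R1) after each step. Stop when $Q$ and $Q'$ lie in different regions.
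\item[(R3)] Examine an unexamined block that contains a marked vertex.
\item[(R4)] Reveal the unrevealed long edges that leave a region or touch the short cluster of a small marked vertex.
\end{itemize}

Let us check that (R2) stops. No path of good blocks joins $Q$ to $Q'$. By planar duality, a single cluster of bad blocks (for the eight-neighbor adjacency) separates them. No such cluster is known when the search starts. Each of them is therefore finite and surrounds $Q$ or $Q'$, so one of the two rays meets it after a number of steps not exceeding its cardinality. The search stops when the first of these clusters is discovered.

Let $\mathcal H$ be the whole history of the algorithm. At the end, let $n$ be the number of examined blocks, $t$ the number of bad ones among them, and $a$ the number of marked vertices. Let $t_0\le CR$ be the number of outer blocks having an inner neighbor. By the previous paragraph, the rays account for at most $2t$ blocks. Hence
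\begin{equation}\label{ncount}
n\le8(t+t_0)+2t+a.
\end{equation}

\begin{lemma}\label{SIZE}
If $K$ is large enough, then $\EE n\le CR$, with $C$ depending on $K$.
\end{lemma}

\begin{proof}
In this proof, $C_1,C_2,\dots$ do not depend on $K$.

\emph{Step 1: the long edges.} By \eqref{per}, the edges revealed because they leave a region have total coupling at most $C_1K^2(t+t_0)$. The other edges revealed by (R4) have total coupling at most $C_1avr^{2-\alpha}\le C_1a/v$.

Given the past, each of these edges is open with probability at most $2\beta J_e$, since this is true even given $\sigma$. Thus
$$\EE a\le C_2K^2\,\EE(t+t_0)+C_2\,\EE a/v.$$
For $v$ large, this and \eqref{ncount} give
\begin{equation}\label{n1}
\EE n\le C_3K^2\,\EE(t+t_0).
\end{equation}

\emph{Step 2: the signs.} We would like to use Lemma \ref{GOOD}, but the revealed signs carry information on unrevealed edges. To control this, we predict each sign before revealing it. We predict the sign of an examined good neighbor if there is one. Otherwise we predict the sign of the first examined good block in the same region, and $+$ if there is none.

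Rule (R1) accounts for at most $8(t+t_0)$ wrong predictions. A new block on a ray comes just after an examined good block, since (R1) has been exhausted, so its prediction is right. A wrong prediction in (R3) triggers (R2), which discovers a new bad block. In total, at most $9(t+t_0)$ predictions are wrong.

For $I\subset\{1,\dots,n\}$, let $\mathcal A_I$ be the algorithm in which the signs are not revealed, and the prediction is declared wrong exactly at the examinations with index in $I$. We stop it after $n$ examinations, or if it cannot proceed. This algorithm only looks at $\omega$.

\emph{Step 3: the bad blocks.} Run $\mathcal A_I$ under $\phi^1_\Lambda$, and split the inner blocks into $25$ classes according to their coordinates modulo $5$. The sets $F_Q$ within one class are disjoint.

Say that $Q$ is touched when a block at distance at most $4$ from it is about to be examined. Until then, no edge of $F_Q$ has been revealed. Fix a class and, only for the analysis, reveal $F_Q$ as soon as a block $Q$ of this class is touched. At most $4n$ blocks of the class are touched and, by Lemma \ref{GOOD}, each is bad with conditional probability at most $K^{-M}$. So $\mathcal A_I$ finds at least $t$ bad blocks with probability at most
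$$25\binom{4n}{\lceil t/25\rceil}K^{-Mt/25}.$$

Now fix integers $n$ and $t\ge\max\{t_0,K^{-3}n\}$. There are at most $K^{54t}$ sets $I$ with $|I|\le18t$, and the binomial coefficient above is at most $(C_4K^3)^t$. We take $M:=1500$ and $K$ large. By \eqref{tilt}, the true algorithm ends with these values of $n$ and $t$ with probability at most $e^{CR}e^{-t}$.

Since always $t\le n\le CR^2$, it follows that $\EE t\le K^{-3}\EE n+CR$. We insert this in \eqref{n1} and take $K>2C_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{INT}]
Fix $K$ as in Lemma \ref{SIZE}, and let $U_i$ be the final regions. The examined blocks of $U_i$ are good and have a common sign $\epsilon_i$, since (R2) does not apply.

Let $P_i$ be the set of the large vertices in these blocks, and let $S$ be the union of the short clusters of the small marked vertices. We set $U_i':=U_i\setminus(P_i\cup S)$.

Given $\mathcal H$, the spins follow an Ising model in which the revealed closed edges are deleted, the revealed open edges are contracted, and the spins of $P_i$ equal $\epsilon_i$. We claim that
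\begin{equation}\label{markov}
\text{an edge from $U_i'$ that is not deleted ends in $U_i'\cup P_i$.}
\end{equation}
Indeed, a marked vertex of $U_i$ lies in $P_i\cup S$, so any $y\in U_i'$ is unmarked. The block of $y$ is then not a neighbor of $\mathcal D$, and the short edges from $y$ stay in $U_i$. The short edges from $y$ to $S$ have been revealed, and they are closed because $y\notin S$. The long edges from $y$ to $S$ or to $U_i^c$ have been revealed by (R4), and they are closed because $y$ is unmarked. This proves \eqref{markov}.

Consequently the configurations $\epsilon_i\sigma|_{U_i'}$ are conditionally independent ferromagnets with nonnegative fields.

Let $W_i\subset U_i'$ be the union of the blocks of $U_i$ at distance at least $3$ from every examined block. Then ii) holds. No edge from $W_i$ is contracted, and no edge from $W_i$ to $W_i\cup P_i$ has been revealed.

Let $x\in W_i$ be within distance $2$ of $W_i^c$. By (R1), all the blocks at distance at most $3$ from that of $x$ lie in $U_i$. One of them must be examined, by the definition of $W_i$. Hence $x$ is within distance $4K$ of $P_i$. In particular $\sum_i|\partial W_i|\le Cn$. Since also $|\Lambda\setminus\bigcup_iW_i|\le C(n+R)$, claim i) follows from Lemma \ref{SIZE}.

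Finally, let $W$ be as in iii). Conditioning on the spins outside $W$ gives fields at most $J(\cdot,W^c)$, and this proves the domination. Every $x\in W$ is within distance $\dist(x,W^c)+4K$ of $P_i$. So $P_i$ produces at $x$ a field at least $h_0\dist(x,W^c)^{-\gamma}$, with $h_0:=A^{-1}(5K)^{-\gamma}$. Removing all the other couplings that are not contained in $W$ can only lower the mean, by the Griffiths inequalities. This completes the proof of iii).
\end{proof}

\section{Translation of the interfaces and proof of Theorem \ref{COUP}}\label{SCOUP}

\begin{proof}[Proof of Theorem \ref{COUP}]
We may suppose that $R$ is large. Sample $\zeta\sim\mu$, and then $\mathcal H$ as in Proposition \ref{INT}. Let $\nu$ be the law of the spins given $\zeta$ and $\mathcal H$. Its average is $\mu$, so it suffices to couple $\nu$ with $\tau_e\nu$. Any such coupling satisfies $\sigma'_x=\sigma_{x-e}$ outside $B_R$.

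Fix $i$ and set $W:=W_i\cap(W_i+e)$. Then
$$|\partial W|\le2|\partial W_i|\qquad\text{and}\qquad|W_i\setminus W|\le|\partial W_i|.$$
Item iii) of Proposition \ref{INT} applies to both $W$ and $W-e$. Hence the two laws of $\epsilon_i\sigma|_W$, under $\nu$ and under $\tau_e\nu$, are dominated by $\mu^+_W$ and have means at least $\langle\sigma_x\rangle_W$.

We couple both of them monotonically below a single sample of $\mu^+_W$. By Corollary \ref{INF}, the expected number of disagreements in $W$ is at most
$$\sum_{x\in W}\big(\mu^+_W(\sigma_x)-\langle\sigma_x\rangle_W\big)\le C|\partial W_i|.$$

By ii), we can do this independently for each $i$. We then sample the remaining spins of each configuration from their conditional laws. By i), the expected total number of disagreements in $B_R$ is at most $CR$.
\end{proof}

\section{Gluing along a circle and proof of Theorem \ref{MAIN}}\label{SMAIN}

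\begin{proof}[Proof of Theorem \ref{MAIN}]
If $m(\beta)=0$, then $\mu^+=\mu^-$ and the Gibbs state is unique. So let $\beta>\beta_c$. Every Gibbs state is a mixture of extremal ones, and distinct extremal states are mutually singular (see \cite{Ge}). By (F1), it is enough to show that $\tau_e\mu=\mu$ for every extremal $\mu$ and each coordinate vector $e$.

Take the coupling of Theorem \ref{COUP}. For integers $\rho\in[R/4,R/2]$, let
$$\Delta_\rho:=\sum_{x\in B_\rho}\Big|\sum_{y\notin B_\rho}J(x-y)(\sigma_y-\sigma'_y)\Big|.$$
Outside $B_R$ we have $\sigma'_y=\sigma_{y-e}$. So, summing by parts and using \eqref{J}, for $x\in B_{R/2}$,
$$\Big|\sum_{y\notin B_R}J(x-y)(\sigma_y-\sigma'_y)\Big|\le CR^{1-\alpha}.$$
These terms contribute at most $CR^{3-\alpha}$ to $\Delta_\rho$.

A pair $x,y$ satisfies $x\in B_\rho$ and $y\notin B_\rho$ for at most $|x-y|$ values of $\rho$. Therefore
$$\sum_\rho\EE\Delta_\rho\le CR^{4-\alpha}+2\sum_z|z|J(z)\ \EE\,\#\{y\in B_R:\sigma_y\ne\sigma'_y\}\le CR.$$
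Hence there are $C_0$, independent of $R$, and $\rho\in[R/4,R/2]$ such that $\PP(\Delta_\rho\le C_0)\ge1/2$. On this event,
$$\mu^{\sigma'}_{B_\rho}(F)\ge e^{-2\beta C_0}\mu^{\sigma}_{B_\rho}(F)$$
for every event $F$ depending only on the spins in $B_\rho$. Taking expectations, and letting $R\to\infty$, we find that
$$\tau_e\mu(F)\ge e^{-2\beta C_0}\big(\mu(F)-\tfrac12\big)$$
for every local event $F$, and thus for every event.

So $\mu$ and $\tau_e\mu$ are not mutually singular. Both being extremal, they coincide.
\end{proof}

\appendix

\section{Coarse graining and proof of Proposition \ref{CG}}\label{APP}

Fix $\beta'\in(\beta_c,\beta)$ and $\theta\in(1/(\alpha-2),1)$. For large $n$, we set here $r:=n^\theta$ and $\ell:=\lceil\log^2n\rceil$. An \emph{$r$-path} is an open path whose edges have length at most $r$. Integer parts are omitted.

\begin{lemma}\label{DISC}
There exists $\delta\in(0,1/10)$ such that, for large $n$, under $\phi^0_{B_{3n}}$ at inverse temperature $\beta'$, the probability that no $r$-path joins $B_\ell$ to $B_{\delta n}^c$ is at most $e^{-c\ell}$.
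\end{lemma}

\begin{proof}
Let $\Lambda:=[-n,n]\times[-8\delta n,8\delta n]$ and $\Lambda':=\Lambda\cap\{|x_2|\le4\delta n\}$. Let $\mathcal E$ be the event that no $r$-path in $\Lambda$ joins $\{x_2\ge2\delta n\}$ to $\{x_2\le-2\delta n\}$. It is decreasing and depends only on the edges contained in $\Lambda\cap\{|x_2|\le3\delta n\}$. The constants $C$ and $\kappa$ below do not depend on $\delta$.

\emph{Step 1: wired boundary condition.} We argue as in \cite{LP}. Let $\pm$ be the boundary condition equal to $+$ on $\{x_2\ge0\}$ and to $-$ elsewhere. Denote by $Z^+,Z^\pm$ the partition functions in $\Lambda$ and by $m^+_x,m^\pm_x$ the magnetizations. Lebowitz's inequality \cite{L} reads
$$\mu^+_\Lambda(\sigma_x\sigma_y)-\mu^\pm_\Lambda(\sigma_x\sigma_y)\ge|m^+_xm^\pm_y-m^+_ym^\pm_x|.$$
Along each column, $m^\pm_x/m^+_x$ goes from $-1$ to $1$, and $m^+_x\ge m(\beta)$. Summing over the vertical edges of length $1$, we get
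$$\partial_\beta\log(Z^+/Z^\pm)\ge c\,m(\beta)^2n.$$
So $Z^\pm/Z^+\le e^{-\kappa n}$ at $\beta'$, for some $\kappa>0$.

This ratio is the $\phi^1_\Lambda$-probability that the upper and lower parts of $\Lambda^c$ are not joined. That happens if $\mathcal E$ occurs, the edges longer than $r$ are closed, and the edges from $\Lambda'$ to $\Lambda^c$ are closed. These edges have total coupling at most $C\delta n+o(n)$, because $n^2r^{2-\alpha}=o(n)$. By the FKG inequality,
\begin{equation}\label{wired}
\log\phi^1_\Lambda(\mathcal E)\le-\kappa n+C\delta n+o(n).
\end{equation}

\emph{Step 2: free boundary condition.} Couple $\omega^0\sim\phi^0_\Lambda(\cdot\mid\mathcal E)$ and $\omega^1\sim\phi^1_\Lambda$ so that $\omega^0\le\omega^1$. Let $\xi^i$ be the partition of $\Lambda'$ induced by the edges of $\omega^i$ not contained in $\Lambda'$, together with the wiring of $\Lambda^c$ if $i=1$. Let $f(\xi)$ be the probability of $\mathcal E$ in $\Lambda'$ with wiring $\xi$.

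The nonnegativity of the relative entropy and Jensen's inequality give, respectively,
$$\log\phi^0_\Lambda(\mathcal E)\le\EE\log f(\xi^0)\qquad\text{and}\qquad\log\phi^1_\Lambda(\mathcal E)\ge\EE\log f(\xi^1).$$
Writing $|\xi|$ for the number of classes, we deduce that
\begin{equation}\label{rank}
\log\phi^0_\Lambda(\mathcal E)\le\log\phi^1_\Lambda(\mathcal E)+\log2\cdot\EE\big(|\xi^0|-|\xi^1|\big).
\end{equation}

Fix $r_0$, and let $Y$ be the set of points of $\Lambda\setminus\Lambda'$ within distance $r_0$ of $\Lambda'$. Let $\pi^i$ be the partition of $Y$ induced by the edges of $\omega^i$ that do not touch $\Lambda'$, again with the wiring if $i=1$. Then $|\xi^0|-|\xi^1|$ is at most the sum of:
\begin{itemize}
\item[(a)] the number of edges from $\Lambda'$ to $Y$, of length at most $r_0$, on which $\omega^0\neq\omega^1$;
\item[(b)] the number of the other edges leaving $\Lambda'$ that are open in $\omega^1$;
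\item[(c)] the difference $|\pi^0|-|\pi^1|$.
\end{itemize}
The expectation of (b) is at most $C(\delta+r_0^{3-\alpha})n+o(n)$.

Near a point of $Y$ at distance at least $\sqrt n$ from the vertical sides of $\Lambda$, the laws of both $\omega^i$ lie between the free and wired measures of a box of radius $\sqrt n/2$. By (F2), both converge locally to $\phi$. Hence (a) has expectation $o(n)$.

As for (c), we have $|\pi^i|=\sum_{z\in Y}1/|\mathcal C^i(z)\cap Y|$, where $\mathcal C^i(z)$ is the cluster of $z$ for the edges defining $\pi^i$. Let $\mathcal C^i_k(z)$ be the corresponding cluster computed inside $B_k(z)$. Replacing $\mathcal C^i(z)$ by $\mathcal C^i_k(z)$ changes the summand by at most
$$1_{\{\mathcal C^i(z)\ne\mathcal C^i_k(z)\}}\big/|\mathcal C^i_k(z)\cap Y|.$$
As $n\to\infty$ and then $k\to\infty$, the expectation of this error tends to that of $1_{\{|\mathcal C|=\infty\}}/|\mathcal C\cap Y|$. Here $\mathcal C$ is the cluster of $z$ for the restriction of $\phi$ to a half-plane, and $Y$ is the boundary strip of this half-plane.

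By \cite{GKN}, a stationary long-range percolation on $\Z\times\mathbb N$ with positive finite energy has at most one infinite cluster. By horizontal stationarity, its intersection with the strip is empty or infinite. So the limit above vanishes, and (c) has expectation $o(n)$.

We now take $\delta$ small and $r_0$ large. Then \eqref{wired} and \eqref{rank} give $\phi^0_\Lambda(\mathcal E)\le e^{-\kappa n/2}$ for large $n$.

\emph{Step 3: localization.} Cover $\Lambda\cap\{|x_2|\le\ell\}$ by at most $Cn/\ell$ boxes $B_\ell(x_j)$ centered on the horizontal axis in $\Lambda$. The event $\mathcal E$ occurs if no $r$-path joins any $B_\ell(x_j)$ to $B_{\delta n}(x_j)^c$ and all the edges longer than $\ell$ that cross the axis are closed. The latter condition has probability $e^{-o(n)}$.

Let $q$ be the probability in the statement. Since $\Lambda\subset B_{3n}(x_j)$, the FKG inequality and the comparison of domains give $q^{Cn/\ell}e^{-o(n)}\le e^{-\kappa n/2}$. This proves the lemma.
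\end{proof}

\begin{proof}[Proof of Proposition \ref{CG}]
Let $N:=\delta n/20$, $n':=3n+5N$ and $L:=2n'$, with $n$ large. Split each edge into two parallel edges, at inverse temperatures $\beta'$ and $\beta-\beta'$. This writes $\omega$ as $\omega'\cup\omega''$.

Call \emph{seed} a vertex from which an $r$-path of $\omega'$ reaches distance $10N$. A site $s$ with $B_L(s)\subset T$ is \emph{regular} if $B_N(s)$ contains a seed, which we take as $a(s)$, and all the seeds in $B_{2N}(s)$ are joined by $\omega$ inside $B_{15N}(s)$. The other sites, with $B_L(s)\not\subset T$, are declared regular. Property ii) holds for regular sites.

We claim that, given the edges not contained in $B_{n'}(s)$, the site $s$ is regular with probability tending to $1$ as $n\to\infty$. Since $n'/N$ is bounded, the proposition then follows from the domination by product measures of \cite{LSS}.

To prove the claim, take $s=0$. Conditionally, $\omega'$ dominates the free measure at $\beta'$. By Lemma \ref{DISC}, with probability tending to $1$, every box $B_\ell(x)$ with $x\in B_{4N}$ contains a seed. We condition on such an $\omega'$. Then $\omega''$ dominates independent edges with probabilities $\tanh((\beta-\beta')J_e)$.

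We merge the seeds by the method of \cite{BT}. Set
$$\rho_i:=4N-\frac{iN}{4\log N},\qquad 0\le i\le4\log N.$$
In round $i$ we add the edges of $\omega''$ contained in $B_{\rho_i}\setminus B_{\rho_{i+1}}$. Let $k_i$ be the number of clusters in $B_{15N}$ that contain a seed of $B_{\rho_i}$ just before round $i$.

Suppose that at least two of these clusters contain seeds of $B_{\rho_{i+1}}$, and let $\mathcal C$ be one of them. The annulus contains $N^c$ disjoint square rings of width $4r$. The middle band of each ring, of width $2r$, is visited by $\mathcal C$ and by another of these clusters. Move along this band from the former to the latter, passing from seed to seed. We find in the ring a vertex of $\mathcal C$ within distance $4\ell$ of a vertex of another of the $k_i$ clusters.

The edge between them is open in $\omega''$ with probability at least $c\ell^{-\gamma}$. Hence $\mathcal C$ merges with another of the $k_i$ clusters, except with probability $\exp(-cN^c\ell^{-\gamma})$.

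By a union bound, with probability tending to $1$ we have $k_{i+1}\le\max\{1,k_i/2\}$ in all the rounds. Since $k_0\le(8N+1)^2$, only one cluster is left after the last round. As $\rho_i\ge2N$ throughout, this proves the claim.
\end{proof}

\end{document}
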